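\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\RR}{\mathbb{R}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sg}{\nabla^{\mathrm{s}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\jD}{\langle D\rangle}
\newcommand{\Tren}{T^{\mathrm{ren}}}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1.}\ }

\begin{document}

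\title{Exact Solutions of the Semiclassical Einstein Equation\\ with Prescribed Classical Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the four-dimensional semiclassical Einstein equation for a free scalar field, without any symmetry assumption.
Take a smooth globally hyperbolic solution of the classical Einstein--Klein--Gordon system with non-compact Cauchy surfaces and positive effective Newton constant.
We prove that on every compact region it is the limit $\hbar\to0$ of exact semiclassical solutions, which have Hadamard states and depend smoothly on $\hbar$.
Moreover, every perturbative solution is the Taylor expansion of such a family.
The renormalization constants are arbitrary, and only the conformally invariant field is excluded.
As an application, we obtain exact solutions in which a black hole loses mass at the Hawking rate during any prescribed finite interval of advanced time.
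\end{abstract}

\section{Introduction}

This paper concerns the classical limit of the \textbf{semiclassical Einstein equation}
\begin{equation}\label{eq:sce}
  G_{ab}+\Lambda g_{ab}=\langle T_{ab}\rangle_\omega
\end{equation}
for a free scalar field on a general four-dimensional spacetime. We set $8\pi\mathrm{G}=c=1$ and keep $\hbar$ as a parameter.
We start from a classical solution, a Hadamard two-point function on it and an arbitrarily large compact region. Under the hypotheses named in the abstract, we construct metrics and Hadamard states that depend smoothly on $\hbar\in[0,\hbar_0]$, reduce to the given data at $\hbar=0$ and solve \eqref{eq:sce} exactly in that region. Their Taylor series in $\hbar$ can be any perturbative solution.

Pinamonti and Siemssen \cite{PS} constructed maximal solutions of \eqref{eq:sce} on flat cosmological spacetimes for a massive conformally coupled field. They asked for an extension to other couplings and geometries, in particular to evaporating black holes, and for a study of the range of validity of the equation.
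General couplings were later treated in cosmology \cite{GS,MPS}, and static and conformally static solutions in \cite{Sanders,JA1,JM}. Without symmetry, Ju\'arez-Aubry \cite{JA2} found analytic solutions of a special type for $\xi=1/2$, leaving the positivity of the state open.

Short-time existence does not show that \eqref{eq:sce} reproduces general relativity. The highest derivatives of the metric carry a factor $\hbar$, and the linearized equation has runaway modes \cite{Horowitz,FW,GMMPS}, whose time scale can be the Planck time.
In applications one therefore replaces \eqref{eq:sce} by its expansion in $\hbar$, following Parker and Simon \cite{ParkerSimon}. Ju\'arez-Aubry, Kay, Miramontes and Sudarsky \cite{JKMS} proposed to call an exact solution \textbf{physical} if it is smooth in $\hbar$ at $\hbar=0$, and conjectured that such solutions have a second-order initial value formulation.
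For the analogous problem of radiation reaction, runaway-free solutions were obtained from a center manifold \cite{KS}. For \eqref{eq:sce} it was, to our knowledge, not known whether physical solutions exist outside special situations, or whether the perturbative series describes any exact solution. Theorems~\ref{thm:main} and~\ref{thm:limit} answer both questions.

\subsection{Families of globally hyperbolic spacetimes}

We fix a smooth globally hyperbolic spacetime $(M,g_0)$ whose Cauchy surfaces are connected and \textbf{not compact}. By \cite{BS} we can write $M=\RR\times\Sigma$, with $\dif t$ and $\partial_t$ timelike and with Cauchy surfaces $\Sigma_t=\{t\}\times\Sigma$.
A \textbf{box} is a set $K=[t_-,t_+]\times\Omega$ with $0<t_-<t_+$ and $\Omega\subset\Sigma$ compact. After a shift of $t$, every compact set lies in a box. We write $K\Subset K'$ if $K$ lies in the interior of $K'$.

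A \textbf{family of metrics} $g_p$ depends smoothly on one or two parameters $p$ in $[0,\varepsilon]$, and equals $g_0$ for $p=0$ and also outside a fixed compact set $C$. We decrease $\varepsilon$ finitely many times without comment. For small $\varepsilon$ the splitting of $M$ has the above properties for every $g_p$, and the causal past of a set $K$ lies in $J^-_{g_0}(K\cup C)$.
We often omit the index $p$. We freely use the Cauchy problem for normally hyperbolic systems \cite{BGP}, whose solutions depend smoothly on parameters. A symmetric tensor is \textbf{conserved} if its divergence vanishes, and $\sg Y$ denotes $\nabla_{(a}Y_{b)}$.

\subsection{The scalar field and its states}

The field obeys
\begin{equation}\label{eq:kg}
  P\varphi\doteq-\Box\varphi+V\varphi=0,\qquad V=m^2+\xi R,\qquad (m,\xi)\neq(0,\tfrac16).
\end{equation}
As in \cite{JKMS}, the constants $m$, $\xi$, $\Lambda$ and the renormalization constants do not depend on $\hbar$.
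The Green operators of $P$ are $\Delta_A$ and $\Delta_R$, and $\Delta=\Delta_A-\Delta_R$.

By a \textbf{bisolution} we mean a real, smooth, symmetric function $W$ on $M\times M$ that solves \eqref{eq:kg} in each argument. It is \textbf{positive} if $W(f,f)\ge0$ for all real test functions $f$. Equivalently, its Cauchy data form a positive semidefinite kernel.
Writing $[\,\cdot\,]$ for the coincidence limit, we associate with $W$ the fields $\Phi=[W]$, $\Psi_{ab}=[\nabla_a\nabla_{b'}W]$ and
\begin{equation}\label{eq:T}
  T_{ab}[W]=\Psi_{ab}-\tfrac12 g_{ab}(\tr\Psi+m^2\Phi)+\xi\,(G_{ab}-\nabla_a\nabla_b+g_{ab}\Box)\Phi .
\end{equation}
The field equation implies
\begin{equation}\label{eq:identities}
  \tfrac12\Box\Phi=\tr\Psi+V\Phi,\qquad
  \nabla^a\Psi_{ab}-\tfrac12\nabla_b\tr\Psi=\tfrac12V\nabla_b\Phi .
\end{equation}
If $T$ is formed by \eqref{eq:T} from an arbitrary pair $(\Phi,\Psi)$, these identities are equivalent, respectively, to
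\begin{equation}\label{eq:trace}
  \tr T=(3\xi-\tfrac12)\Box\Phi-m^2\Phi,\qquad \nabla^aT_{ab}=0 .
\end{equation}

A \textbf{Hadamard two-point function} $w$ is a distribution of positive type on $M\times M$ that solves \eqref{eq:kg} in each argument, has antisymmetric part $\frac{\im}{2}\Delta$ and satisfies the Hadamard condition \cite{KW}. Thus $w$ is smooth at spacelike separation. Near the diagonal, its difference from the Hadamard parametrix $\mathcal H^N$ truncated at order $N$ is $C^k$, with $k\to\infty$ as $N\to\infty$. Such functions always exist \cite{FNW}.
Point splitting, with any fixed choice of renormalization constants, gives a smooth conserved tensor $\Tren[w]$ \cite{Moretti2}. If $W$ is a positive bisolution, then $w+W$ is again a Hadamard two-point function, and
\begin{equation}\label{eq:affine}
  \Tren[w+W]=\Tren[w]+T[W].
\end{equation}

\subsection{The equation and its classical limit}

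We use quasi-free states $\omega$ of the field algebra with commutator $\im\hbar\Delta$. Their one-point function is a smooth real solution $\phi$ of \eqref{eq:kg}, and their two-point function is $\phi\otimes\phi+\hbar w$. Equation \eqref{eq:sce} then says that the \textbf{error}
\begin{equation}\label{eq:error}
  \cE\doteq G+\Lambda g-T[\phi\otimes\phi]-\hbar\,\Tren[w]
\end{equation}
vanishes. The error is always conserved. A \textbf{classical solution} is a pair $(g_0,\phi_0)$ with $P\phi_0=0$ and with $\cE=0$ at $\hbar=0$. We always assume that the effective Newton constant is positive, that is,
\begin{equation}\label{eq:newton}
  \xi\phi_0^2<1 .
\end{equation}
This is automatic if $\xi\le0$ or $\phi_0=0$.

\begin{definition}\label{def:smooth}
Let $g_p$ be a family of metrics. A family $(g_p,\phi_p,w_p)$ is \textbf{smooth} if $\phi_p$ is jointly smooth, $w_p(f,f')$ is smooth in $p$ for all test functions, and the following holds jointly in $(p,x,y)$ near every pair of points at equal time. If the points are distinct, $w_p$ is smooth. If they coincide, $w_p-\mathcal H^N_p$ is $C^k$, with $k\to\infty$ as $N\to\infty$.
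\end{definition}

For a smooth family, $\Tren[w_p]$ is jointly smooth. We write $O(\hbar^n)$, $n\le\infty$, for a smooth quantity whose $\hbar$-derivatives of order less than $n$ vanish at $\hbar=0$.

We never invert the higher-derivative operator responsible for the runaway modes. Instead we fix the metric by perturbation theory and absorb the remaining error into the state by means of \eqref{eq:affine}. This requires solving $T[W]=S$ over long times with $W$ positive, which is done in section~\ref{sec:states}.
In section~\ref{sec:pert} we make the error $O(\hbar^\infty)$. Section~\ref{sec:exact} contains the main theorems and the application to black holes, and section~\ref{sec:final} discusses their scope. Some analytic tools are collected in the appendix.

\section{States with prescribed stress-energy tensor}\label{sec:states}

In this section $g_p$ is any family of metrics, and no field equation is imposed on it.
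We build bisolutions from products of two waves, one of which jumps across a light cone. Such waves are a known tool in inverse problems for wave equations, which are dual to our problem; see in particular \cite{ORS,FO}.
The terms \emph{smooth family of operators}, \emph{operator of order $r$} and \emph{Volterra operator} are defined in the appendix.

\subsection{Waves supported in light cones}

Let $\theta$ be the Heaviside function. If $\nabla\psi$ is null, put $\cL=2\nabla^a\psi\nabla_a+\Box\psi$. With $\sigma=\psi-s$, where $s$ is a constant, we have for smooth $u$
\begin{equation}\label{eq:progressing}
  P\big(u\,\theta(\sigma)\big)=(Pu)\,\theta(\sigma)-(\cL u)\,\delta(\sigma),\qquad
  P(u\sigma^j)=(Pu)\,\sigma^j-j(\cL u)\,\sigma^{j-1}.
\end{equation}

\begin{lemma}\label{lem:cones}
Let $t(x_0)\ge0$. For every direction in a non-empty open set of null directions at $x_0$ there are a number $t_1$, a coordinate neighborhood $U\subset\{-1<t<t_1\}$ of $x_0$, a point $q\in\Sigma$, smooth functions $\psi$ on $U$ and $a$ on $\RR\times U$, and weak solutions $v_s$, $s\in\RR$, of \eqref{eq:kg} on $\{-1<t<t_1\}$ with the following properties.
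\begin{enumerate}
\item[a)] $\nabla\psi$ is null and nowhere zero, and for $p=0$ it has the given direction at $x_0$. The sets $F_s=J^+((s,q))$ satisfy $F_s\cap U=\{\psi\ge s\}$.
\item[b)] $\supp v_s\subset F_s$, and $v_s=a(s,\cdot)\,\theta(\psi-s)$ on $U$. The function $a_0(x)=a(\psi(x),x)$ has no zeros.
\item[c)] $\psi$ and $a$ are smooth in $p$, and $f\mapsto\int f(s)v_s\,\dif s$ is a smooth family of operators from $C_c^\infty(\RR)$ to smooth solutions.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{The cones.}
For $p=0$ the set $J^-(x_0)\cap\Sigma_{-3}$ is compact and non-empty. Since $\Sigma$ is connected and not compact, this set has a boundary point, which is joined to $x_0$ by an achronal null geodesic $\gamma$. Let $\gamma$ cross $\Sigma_{-2}$ at $(-2,q_0)$ with direction $n_0$. Because $\gamma$ is achronal from $\Sigma_{-3}$ on, none of its later points up to $x_0$ is conjugate to $(-2,q_0)$ or joined to it by a second null geodesic \cite[Ch.~10]{ONeill}.

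Let $\Gamma(s,n,r)$ be the point at time $r$ on the future null $g_p$-geodesic that leaves $(s,q)$ in the direction $n$.
For $(p,q)=(0,q_0)$ the differential of $\Gamma$ is invertible on the segment $\{-2\}\times\{n_0\}\times[-\frac32,t(x_0)]$. Indeed, varying $n$ gives two Jacobi fields that are orthogonal to $\dot\gamma$ and independent modulo $\dot\gamma$, whereas varying $s$ gives one whose product with $\dot\gamma$ is a non-zero constant. Moreover, $\Gamma$ is injective on the segment.
Hence there are neighborhoods $I$ of $-2$ and $\mathcal N$ of $n_0$ and a time $t_1>t(x_0)$ such that, for $(p,q)$ near $(0,q_0)$, $\Gamma$ maps $I\times\mathcal N\times[-\frac32,t_1]$ diffeomorphically onto a tube. Let $\psi$ be the coordinate $s$ on this tube. Its level sets are pieces of light cones, so $\nabla\psi$ is null and tangent to their generators.

Clearly $\{\psi\ge s\}\subset F_s$. We claim that the reverse inclusion holds in the tube once the neighborhoods and $t_1-t(x_0)$ are small.
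Otherwise there are $(p_i,q_i,s_i,n_i)\to(0,q_0,-2,n_0)$ and $r_i\to r\le t(x_0)$ such that $y_i=\Gamma(s_i,n_i,r_i)$ lies in $F_{s_i'}$ for some $s_i'>s_i$. Take $s_i'$ maximal. Then $y_i\in\partial F_{s_i'}$, so $y_i=\Gamma(s_i',n_i',r_i)$ for some $n_i'$.
Along a subsequence $(s_i',n_i')\to(s',n')$, where $s'\ge-2$ and $\Gamma(s',n',r)=\Gamma(-2,n_0,r)$. Achronality forces $s'=-2$, and uniqueness of the geodesic forces $n'=n_0$. This contradicts the injectivity of $\Gamma$ on the tube.

A null geodesic through $x_0$ that is close to $\gamma$ crosses $\Sigma_{-2}$ at some $(-2,q)$ with $q$ near $q_0$, and is a generator of the tube belonging to this $q$. This gives the open set of directions.

\step{The waves}
Solve $\cL a_0=0$ and $\cL a_{j+1}=Pa_j$ along the generators. At $t=-\frac32$ let $a_0$ be a cut-off function in $I\times\mathcal N$ equal to $1$ near $(-2,n_0)$, and let $a_j=0$ for $j>0$. All $a_j$ are supported in one compact subset of the tube.
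Borel's lemma gives $a\sim\sum_j a_j\sigma^j/j!$ with the same support and smooth in $p$. By \eqref{eq:progressing}, $P(a\,\theta(\sigma))$ is smooth in $(p,s,x)$ and supported in $F_s$. The solution with this source and zero data at $t=-\frac32$ has the same two properties. We subtract it from $a\,\theta(\sigma)$ to obtain $v_s$, and absorb it into $a$ on a small neighborhood $U$ of $x_0$. Property c) follows from this explicit form of $v_s$.
\end{proof}

\subsection{Products of waves}

In the next two lemmas $\tau\ge0$. The functions $f$ and tensors $S$ are smooth on $\{t\le\tau+d\}$ and vanish for $t\le\tau$, and $\cL^{-1}$ is the inverse of $\cL$ on such functions.

\begin{lemma}\label{lem:product}
In the situation of lemma~\ref{lem:cones}, let $U'\subset U$ be compact. For sufficiently small $d>0$, independently of $\tau$, there is a smooth family of operators that assigns to each $f$ supported in $U'$ a bisolution $W$ and a vector field $Y$ with the following properties on $\{-1<t\le\tau+d\}$. The fields $\Phi[W]$, $\Psi[W]$ and $Y$ are supported in $J^+(\supp f)$, and
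\begin{equation}\label{eq:product}
  \Psi[W]+\sg Y=a_0\,(\cL^{-1}Pf)\,\dif\psi\otimes\dif\psi+\mathcal Bf,
\end{equation}
where $\mathcal B$ has order $0$.
\end{lemma}

\begin{proof}
Choose $d$ so small that the part of $J^+(\supp f)$ in $\{t\le\tau+d\}$ lies in a fixed compact subset of $U$.

\step{The second wave}
On $\{t\le\tau+d\}$ put
\begin{equation}\label{eq:uret}
  \mathring u_s=-\Delta_R\big((\cL f)\,\delta(\psi-s)\big).
\end{equation}
Its support lies in $F_s\cap J^+(\supp f)$, and it vanishes for $s$ outside a fixed compact interval.
Let $f_0=f$ and $f_{j+1}=\cL^{-1}Pf_j$, and take a Borel sum $\tilde u\sim\sum_jf_j\sigma^j/j!$, smooth in $p$ and supported in $J^+(\supp f)$. By \eqref{eq:progressing},
\[
  P\big(\tilde u\,\theta(\sigma)\big)=\rho_s-(\cL f)\,\delta(\sigma),
\]
where $\rho_s$ is jointly smooth and supported in $F_s$. Hence $\mathring u_s=\tilde u\,\theta(\sigma)-\Delta_R\rho_s$. As a function of $(p,\sigma,y)$, $\mathring u_s(y)$ is therefore smooth on $\{\sigma\ge0\}$, with $\sigma$-derivatives $f_j$ at $\sigma=0$. By the closed graph theorem it depends continuously on $f$ in the $C^\infty$ topology.

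Extend this function to $\sigma<0$ by Seeley's continuous linear extension operator \cite{Seeley}, keeping the support compact. Let $u_s$ be the smooth solution of \eqref{eq:kg} on $M$ that has the Cauchy data of the extension on $\Sigma_{\tau+d}$. It is smooth and compactly supported in $s$.
The interior of $F_s$ is a future set on which $P\mathring u_s=0$. Uniqueness for the backward Cauchy problem therefore gives
\begin{equation}\label{eq:agree}
  u_s=\mathring u_s\quad\text{in the interior of }F_s,\quad t\le\tau+d .
\end{equation}

\step{The bisolution}
By lemma~\ref{lem:cones}\,c), the function
\[
  W^\circ(x,y)=\int v_s(x)\,u_s(y)\,\dif s
\]
is smooth and solves \eqref{eq:kg} in both arguments. It extends to $M\times M$ by Cauchy evolution. Let $W$ be its symmetric part and $Y_a=-[\nabla_aW^\circ]$.

If $x\in F_s$ and $y\in I^+(x)$, then $y$ is interior to $F_s$. So by \eqref{eq:agree}, $W^\circ(x,y)=0$ whenever $t(x)>-1$, $t(y)\le\tau+d$ and $y\in I^+(x)\setminus J^+(\supp f)$. Being smooth, $W^\circ$ then vanishes to infinite order on the diagonal outside $J^+(\supp f)$. This proves the statement on supports.

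\step{The coincidence limit}
Synge's rule gives $\Psi[W]+\sg Y=-[\nabla\nabla W^\circ]$, with both derivatives acting on $x$. For $x\in U$ we have $W^\circ(x,y)=\int_{-\infty}^{\psi(x)}a(s,x)u_s(y)\,\dif s$. We differentiate twice and use that $u_s(x)=f(x)$ and $\partial_su_s(x)=-f_1(x)$ at $s=\psi(x)$. The result is
\[
  -[\nabla\nabla W^\circ]=a_0f_1\,\dif\psi\otimes\dif\psi+\kappa f-\int\mathring u_s\,\nabla\nabla a(s,\cdot)\,\dif s
\]
with a smooth tensor $\kappa$ independent of $f$.
By \eqref{eq:uret}, the components of the last term at $x$ have the form $\big(\Delta_R(k(\cdot,x)\cL f)\big)(x)$, where $k(y,x)$ is a component of $(\nabla\nabla a)(\psi(y),x)$.
We cut $k$ off inside $U\times U$ and expand it in a Fourier series in $x$. The coefficients decrease rapidly in every $C^l$ norm. Since $\cL$ has order $1$ and $\Delta_R$ has order $-1$, the last term has order $0$.
\end{proof}

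\subsection{Inversion of the stress-energy tensor}

The leading term in \eqref{eq:product} points in a single null direction. Twelve directions suffice to reach every tensor.

\begin{lemma}\label{lem:decomp}
Every $x_0$ with $t(x_0)\ge0$ has a neighborhood $U$ carrying twelve sets of data $\psi_j$, $a_{0,j}$, $\cL_j$ as in lemma~\ref{lem:cones}, such that every symmetric tensor $S$ supported in a given compact subset of $U$ can be written as
\begin{equation}\label{eq:decomp}
  S=\sum_{j=1}^{12}a_{0,j}\,(\cL_jc_j)\,\dif\psi_j\otimes\dif\psi_j+\sg Y+S' .
\end{equation}
Here $S\mapsto c_j,Y,S'$ are smooth families of operators of order $-1$, whose values are supported in a fixed compact subset of $U$.
\end{lemma}

\begin{proof}
No non-zero linear form vanishes on an open part of the null cone, and a quadratic form that does is a multiple of the metric. We can therefore choose twelve directions from the open set of lemma~\ref{lem:cones}, one after another, with two properties: any four of the vectors $\ell_j=\nabla\psi_j$ are independent, and any nine of the tensors $\dif\psi_j\otimes\dif\psi_j$ form a basis of the trace-free symmetric tensors. Both persist on a small $U$ for small $p$.

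In the coordinates of $U$ let $\jD=(1-\sum_{i=1}^3\partial_i^2)^{1/2}$, and let $\Theta f(t)=\int_{-\infty}^te^{-(t-t')\jD}f(t')\,\dif t'$. The operator $\Theta$ has order $-1$. To see this, extend $f$ from $\{t\le T\}$ to $\RR^4$ with comparable Sobolev norm, which does not change $\Theta f$ for $t\le T$, and note that the Fourier multiplier of $\Theta$ has modulus $(1+|\zeta|^2)^{-1/2}$, $\zeta\in\RR^4$. Furthermore,
\[
  f=\partial_t\Theta f-\sum_{i=1}^3\partial_i\big(\partial_i\jD^{-1}\Theta f\big)+\jD^{-1}\Theta f .
\]
We multiply by a cut-off function equal to $1$ on the support of $f$, move it inside the derivatives and express these through four of the $\ell_j$. For every set $J$ of four indices this gives
\begin{equation}\label{eq:split}
  f=\sum_{j\in J}\ell_j(A_jf)+A_0f,
\end{equation}
with operators $A_j$, $A_0$ of order $-1$ whose values have compact support in $U$.

From now on we calculate modulo operators of order $-1$ applied to $S$. By \eqref{eq:split}, $\tr S\equiv\dv Y$ with $Y=\sum_{j\in J}(A_j\tr S)\ell_j$. It remains to treat the trace-free part of $S-\sg Y$, which has order $0$.

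Apply \eqref{eq:split} nine times to its components in a frame of trace-free tensors. In each term, always use four indices that have not yet occurred in that term; this is possible because $12-8=4$. We obtain a finite sum of terms $\ell_{j_1}\cdots\ell_{j_9}F$, with distinct indices and with $F$ trace-free and of order $-9$.
Expand $F=\sum_iF_i\,\dif\psi_{j_i}\otimes\dif\psi_{j_i}$, and in the $i$th summand commute $\ell_{j_i}$ to the left. All commutator terms have order $-1$. What is left is $\sum_j(\ell_jc_j')\,\dif\psi_j\otimes\dif\psi_j$ with $c_j'$ of order $-1$. Put $c_j=c_j'/(2a_{0,j})$.
\end{proof}

We can now prescribe $\Psi$, up to a symmetrized gradient, for a short time and without changing it at earlier times.

\begin{lemma}\label{lem:step}
Let $D\subset\{t>-1\}$ be compact. There is $d>0$ such that for every $\tau\ge0$ there is a smooth family of operators $S\mapsto(W,Y)$, defined on smooth symmetric tensors that vanish for $t\le\tau$, with the following properties. The fields $\Phi[W]$, $\Psi[W]$ and $Y$ vanish for $-1<t\le\tau$, and
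\[
  \Psi[W]+\sg Y=S\quad\text{on }D\cap\{t\le\tau+d\}.
\]
\end{lemma}

\begin{proof}
We may cut $S$ off outside $D$. Choose finitely many functions $\chi_i$, each compactly supported in a neighborhood as in lemma~\ref{lem:decomp}, whose sum $\chi$ equals $1$ on $D\cap\{t\ge0\}$. Decompose each $\chi_iS$ by \eqref{eq:decomp}. For each of the resulting functions $c=c_j$, with $\cL=\cL_j$, put
\[
  b=\Delta_Rc,\qquad f=\cL^2b .
\]
For small $d$ the function $f$ is supported in a fixed compact subset of $U$, and lemma~\ref{lem:product} applies to it.
The map $S\mapsto b$ is a Volterra operator of order $-2$, so $S\mapsto\mathcal Bf$ is one of order $0$.
The identity $P\cL^2=\cL^2P+2\cL[P,\cL]+[[P,\cL],\cL]$ gives
\[
  \cL^{-1}Pf=\cL c+2[P,\cL]\,b+\cL^{-1}[[P,\cL],\cL]\,b .
\]
Both commutators are differential operators of second order, so the last two terms are also Volterra operators of order $0$ applied to $S$.

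We add the pairs $(W,Y)$ from lemma~\ref{lem:product} and the vector fields from \eqref{eq:decomp}. This gives an operator $S\mapsto(W,Y)$ with
\[
  \Psi[W]+\sg Y=\chi S+\mathcal VS\quad\text{for }-1<t\le\tau+d,
\]
where $\mathcal V$ is a Volterra operator of order $0$ whose values are supported in a fixed compact set. By lemma~\ref{lem:volterra} we may apply this operator to $(1+\mathcal V)^{-1}S$ in place of $S$. The right-hand side then equals $S$ wherever $\chi=1$. Finally we extend $Y$ to later times by Seeley's operator.
\end{proof}

\begin{proposition}\label{prop:inverse}
Let $K\Subset K'$ be boxes. There is a smooth family of operators $\mathcal R$ from smooth symmetric tensors to bisolutions such that $\mathcal RS$ depends only on the restriction of $S$ to $K'$, and $T[\mathcal RS]=S$ on $K$ whenever $S$ is conserved on $K'$.
\end{proposition}

\begin{proof}
Let $t_+$ be the final time of $K$. By lemma~\ref{lem:extension} we may assume that $S$ vanishes for $t\le0$ and is conserved for $t\le t_+$.
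Let $\Phi_0$ be the solution of $(3\xi-\frac12)\Box\Phi_0-m^2\Phi_0=\tr S$ that vanishes for $t\le0$. This is a wave equation if $\xi\ne\frac16$, and otherwise an algebraic equation, solvable because $m\ne0$.
Then solve the algebraic relation \eqref{eq:T}, with $T=S$ and $\Phi=\Phi_0$, for a tensor $\Psi_0$. By \eqref{eq:trace}, the pair $(\Phi_0,\Psi_0)$ satisfies \eqref{eq:identities} for $t\le t_+$.

Let $D=J^-_{g_0}(K\cup C)\cap\{0\le t\le t_+\}$. Choose a compact neighborhood $D_0\subset\{t>-1\}$ of $D$, let $d$ be given by lemma~\ref{lem:step} for $D_0$, and choose compact sets $D\Subset D_n\Subset\dots\Subset D_1\Subset D_0$ with $nd>t_+$.
Apply lemma~\ref{lem:step} to $\Psi_0$ with $\tau=0$. Multiply the remainder by a cut-off function supported in $D_0$ and equal to $1$ on $D_1$. The product vanishes for $t\le d$, so we can apply the lemma to it with $\tau=d$. We continue in this way and add the results. After $n$ steps we have $(W,Y)$ with
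\[
  \Psi_0-\Psi[W]=\sg Y\quad\text{near }D,
\]
and $\Phi[W]$, $\Psi[W]$ and $Y$ vanish for $-1<t\le0$.

Put $\eta=\Phi_0-\Phi[W]$. Subtracting the identities \eqref{eq:identities} for the two pairs gives
\[
  \Box\eta=2\dv Y+2V\eta,\qquad \Box Y_b+R_b{}^cY_c=V\nabla_b\eta
\]
on $J^-(K)\cap\{t>-1\}$. This is a homogeneous normally hyperbolic system with zero data, so $\eta$ and $Y$ vanish there, with all their derivatives. Hence $T[W]=S$ on $K$, and we set $\mathcal RS=W$.
\end{proof}

\subsection{Positivity}

The bisolution $\mathcal RS$ is in general not positive. For $m=\xi=0$, solving $T[W]=S$ with $W$ positive amounts to inducing a prescribed tensor $\Psi$ by a map into Hilbert space whose components solve the wave equation. As in Nash's embedding theorem \cite{Nash}, we look for one configuration all of whose small perturbations can be realized.

Fix boxes $K\Subset K'$. Choose a compact domain in $\Sigma$ whose interior contains the projections of $C$ and of $J^-_{g_0}(K'\cup C)\cap\{t\ge0\}$. Embed it in a closed Riemannian manifold $\hat\Sigma$, and extend the metrics $g_p$ from this domain to $\RR\times\hat\Sigma$, keeping $\dif t$ timelike.
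From now on $\jD=(1-\nabla^2_{\hat\Sigma})^{1/2}$, and $\mathrm{OP}^r$ is the Fr\'echet space of pseudodifferential operators on $\hat\Sigma$ with symbols in $S^r_{1,0}$ \cite{Taylor}.
Let $0\le\beta\in C_c^\infty(\RR)$ equal $1$ on $[0,1]$. The smoothing operators
\[
  B_j=2^{-6j}\beta(2^{-j}\jD),\qquad j\ge0,
\]
are non-negative and form a bounded subset of $\mathrm{OP}^{-6}$. We let them act diagonally on $L^2(\hat\Sigma;\mathbb C^2)$. Let $\mathfrak H$ be the Fr\'echet space of Hermitian smoothing operators on that Hilbert space. If $c_j$ decreases faster than every power of $2^{-j}$, then $\sum_jc_jB_j$ converges in $\mathfrak H$.

\begin{lemma}\label{lem:dominate}
For every bounded set $\mathfrak B\subset\mathfrak H$ there is such a sequence $c_j\ge0$ with
\[
  \pm H\le\sum_jc_jB_j\quad\text{for all }H\in\mathfrak B,\qquad
  \sum_jc_j\le C_0\sup_{H\in\mathfrak B}\|\jD H\jD^7\|,
\]
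where $C_0$ is a numerical constant.
\end{lemma}

\begin{proof}
Let $\pi_j$ be the spectral projection of $\jD$ for $(2^{j-1},2^j]$, so that $\pi_j\le2^{6j}B_j$. Since $\|\pi_iH\pi_j\|$ is symmetric in $i$ and $j$,
\[
  |\langle f,Hf\rangle|\le\sum_{i,j}\|\pi_iH\pi_j\|\,\|\pi_if\|\,\|\pi_jf\|\le\sum_{i,j}\|\pi_iH\pi_j\|\,\|\pi_jf\|^2 .
\]
Take $c_j=2^{6j}\sup_{H\in\mathfrak B}\sum_i\|\pi_iH\pi_j\|$. The remaining claims follow from the bound $\|\pi_iH\pi_j\|\le2^{1-i}2^{l(1-j)}\|\jD H\jD^l\|$, valid for all $l\ge0$.
\end{proof}

Next we turn the $B_j$ into positive bisolutions whose stress-energy tensors do not oscillate, although their frequencies tend to infinity. For this the two signs of the frequency must be uncorrelated. We separate them as in the pseudodifferential construction of Hadamard states \cite{GW}.

\begin{lemma}\label{lem:egorov}
There are smooth families of operators $\cW$, from $\mathfrak H$ to bisolutions on $M$ with compactly supported Cauchy data, and $\mathcal K$, from bisolutions to $\mathfrak H$, such that:
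\begin{enumerate}
\item[a)] $\cW H$ is positive if $H\ge0$, and $\cW\mathcal KW=W$ near $K'\times K'$;
\item[b)] every derivative of $T[\cW B_j]$ in $p$ and $x$ is bounded on $K'$, uniformly in $j$ and $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying Cauchy data on $\Sigma_0$ in both arguments by a cut-off function equal to $1$ near $J^-_{g_0}(K'\cup C)\cap\Sigma_0$ transfers bisolutions between $M$ and $\RR\times\hat\Sigma$. It preserves positivity and changes nothing near $K'\times K'$. We may thus work on $\RR\times\hat\Sigma$.

Up to a positive factor, $P=\partial_t^2+b_1\partial_t+b_2$ with spatial differential operators $b_i$ of order $i$. The characteristic roots are real and distinct. The equation
\[
  \im\,\partial_tA-A^2+\im\,b_1A+b_2=0
\]
can therefore be solved modulo smoothing operators, order by order in the symbol. This gives $A_\pm\in\mathrm{OP}^1$, smooth in $(p,t)$, whose principal symbols are the two roots. By G\aa rding's inequality, adding a fixed operator of finite rank to $A_+$ makes $A_+-A_-$ invertible at $t=0$.

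Let $\mathcal S_\pm f$ be the solution of \eqref{eq:kg} with data $(f,\im A_\pm f)$ at $t=0$, and let $\mathcal S(f_+,f_-)=\mathcal S_+f_++\mathcal S_-f_-$. The map $Q$ from $(f_+,f_-)$ to the data of this solution is invertible, and $Q^{\pm1}$ are matrices of pseudodifferential operators, smooth in $p$.
Define $\cW H$ as the real part of the kernel of $\mathcal SH\mathcal S^*$. Define $\mathcal KW=Q^{-1}\mathsf W(Q^{-1})^*$, where $\mathsf W$ is the operator whose kernel is the matrix of Cauchy data of $W$. Then a) holds.

Let $U_\pm(t)$ be the propagator of $\partial_t-\im A_\pm$. Modulo smoothing operators that are smooth in $(p,t)$, we have $\mathcal S_\pm(t)=U_\pm(t)$ and $\partial_t\mathcal S_\pm(t)=\im A_\pm U_\pm(t)$.
For scalar $B\in\mathrm{OP}^{-6}$ the operator $B_\pm=U_\pm BU_\pm^*$ satisfies
\[
  \partial_tB_\pm=\im[A_\pm,B_\pm]+\im B_\pm(A_\pm-A_\pm^*),\qquad A_\pm-A_\pm^*\in\mathrm{OP}^0 .
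\]
By Egorov's theorem \cite{Taylor}, it is a smooth function of $(p,t)$ with values in $\mathrm{OP}^{-6}$. Indeed, its symbol is obtained from transport equations with smooth coefficients, and the remainder is smoothing by Duhamel's formula.

Now $\mathcal SB\mathcal S^*=\sum_\pm\mathcal S_\pm B\mathcal S_\pm^*$ has no mixed terms. At equal times, this kernel and its derivatives of order at most one in each argument are thus kernels of operators in $\mathrm{OP}^{-4}$, smooth in $(p,t)$. Since $\dim\hat\Sigma=3$, their restrictions to the diagonal are absolutely convergent integrals of symbols, and are smooth.
So $\Phi$, $\Psi$ and $T$ are smooth in $(p,x)$ for every $B\in\mathrm{OP}^{-6}$. By the closed graph theorem they depend continuously on $B$ in the $C^\infty$ topology. This proves b), because the $B_j$ are bounded in $\mathrm{OP}^{-6}$.
\end{proof}

\begin{definition}
A positive bisolution $A$ for $g_0$ is a \textbf{reservoir} for the family $g_p$ and the boxes $K\Subset K'$ if the following holds. Let $S_p$ be any smooth family of symmetric tensors, $g_p$-conserved on $K'$, with $S_0=T[A]$ on $K'$. Then for small $p$ there is a smooth family of positive bisolutions $W_p$ with $T[W_p]=S_p$ on $K$.
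\end{definition}

\begin{proposition}\label{prop:reservoir}
For every family of metrics and all boxes $K\Subset K'$ there is a reservoir with compactly supported Cauchy data.
\end{proposition}

\begin{proof}
Put $H_{j,p}=\mathcal K\mathcal R\,T[\cW B_j]$. By lemma~\ref{lem:egorov}\,b), these operators and each of their $p$-derivatives are bounded in $\mathfrak H$, uniformly in $j$ and $p$. By proposition~\ref{prop:inverse},
\begin{equation}\label{eq:trade}
  T[\cW H_{j,p}]=T[\cW B_j]\quad\text{on }K .
\end{equation}
Lemma~\ref{lem:dominate} gives $0\le H_*\in\mathfrak H$ with $H_{j,p}\le H_*$ for all $j$ and $p$. Let $A$ be the value of $\cW H_*$ at $p=0$.

Given $S_p$ as in the definition, put $E_p=\mathcal K\mathcal R\,(S_p-T[\cW H_*])$. This is smooth in $p$, and $E_0=0$. For small $\varepsilon$, lemma~\ref{lem:dominate} therefore gives constants $c_j\ge0$ with $\sum_jc_j\le1$ and $-E_p\le\sum_jc_jB_j$ for all $p$. Both brackets in
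\[
  H_p=\Big(H_*-\sum_jc_jH_{j,p}\Big)+\Big(\sum_jc_jB_j+E_p\Big)
\]
are non-negative, and $H_p\in\mathfrak H$ is smooth in $p$. By \eqref{eq:trade} the two sums cancel in $T[\cW H_p]$ on $K$, which leaves $T[\cW H_*]+T[\cW E_p]=S_p$.
\end{proof}

Later the family of metrics will itself be built from the reservoir. We therefore need a reservoir that does not depend on the family.

\begin{proposition}\label{prop:universal}
For all boxes $K\Subset K'$ there is a positive bisolution $A$ for $g_0$ that is a reservoir for every family of metrics. If a compact Lie group acts on $\Sigma$ and preserves $g_0$, then $A$ can be chosen invariant.
\end{proposition}

\begin{proof}
Choose a box $K''\Supset K'$. Let $A$ be given by proposition~\ref{prop:reservoir} for the constant family $g_0$ and the boxes $K'\Subset K''$.
Now let $g_p$ be any family, and let $A'$ be a reservoir for $g_p$ and $K\Subset K'$. The defining property of $A$, applied to the tensors $T[A]-\kappa T[A']$ with parameter $\kappa$, yields $\kappa>0$ and a positive bisolution $W'$ for $g_0$ such that
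\[
  T[A]=\kappa T[A']+T[W']\quad\text{on }K' .
\]
Let $W'_p$ be the bisolution for $g_p$ with the Cauchy data of $W'$. If $S_p$ is conserved on $K'$ and $S_0=T[A]$ there, the defining property of $A'$ applies to $\kappa^{-1}(S_p-T[W_p'])$ and gives positive bisolutions $W_p''$. Then $W_p=W_p'+\kappa W_p''$ solves $T[W_p]=S_p$ on $K$.

The argument also works for every $\tilde A\ge A$, after adding $\tilde A-A$ to $W'$. The Cauchy data of the orbit of $A$ under a compact group form a bounded set of smooth kernels with support in one compact set. Lemma~\ref{lem:dominate}, applied directly to these data on a sufficiently large $\hat\Sigma$ and followed by a cut-off, gives a bisolution that dominates the whole orbit. Its group average is an invariant $\tilde A\ge A$.
\end{proof}

\section{Perturbative solutions}\label{sec:pert}

We shall modify metrics only for $t\ge0$ and keep the state fixed at earlier times.

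\begin{lemma}\label{lem:continuation}
Let $(g_p,\phi_p,w_p)$ be a smooth family, and let $\tilde g_p$ be a family of metrics equal to $g_p$ for $t<0$. Let $\tilde\phi_p$ and $\tilde w_p$ be the solutions of the field equation for $\tilde g_p$ that equal $\phi_p$ and $w_p$ for $t<0$. Then this \textbf{continuation} $(\tilde g_p,\tilde\phi_p,\tilde w_p)$ is a smooth family. If $p=\hbar$ and $\tilde g-g=O(\hbar^n)$, then $\tilde\phi-\phi$ and $(\tilde w-w)(f,f')$ are $O(\hbar^n)$ too.
\end{lemma}

\begin{proof}
Let $\chi(t)$ pass from $1$ to $0$ inside $(-2,-1)$, and put $Zf=\tilde P(\chi\tilde\Delta f)$. Then $\tilde w(f,f')=w(Zf,Zf')$. This gives positivity, the commutator and the smoothness of $\tilde w(f,f')$ in $p$. It also gives the last statement, since the Taylor coefficients of $\tilde\phi$ and $Zf$ of order less than $n$ are determined by those of $\tilde g$. Each $\tilde w_p$ is Hadamard by the propagation theorem of \cite{FSW,KW}. For the joint regularity we repeat the argument of \cite{FSW} with parameters.

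Work in $D=J^-_{g_0}(C')\cap\{t\ge-1\}$, where the compact set $C'$ is arbitrarily large. Choose a cut-off function $\zeta(x,y)$ equal to $1$ near the diagonal and supported where $\tilde{\mathcal H}_p^N$ is defined for all $p$. There is $d>0$ such that any two points of $D$ whose times differ by at most $2d$ are either spacelike separated for all $p$ or lie in the interior of $\{\zeta=1\}$.
The Hadamard coefficients are smooth in $p$ by their transport equations, and they are symmetric \cite{Moretti1}. On such pairs, $\tilde P$ applied to either argument of $e_p=\tilde w_p-\zeta\tilde{\mathcal H}^N_p$ is therefore jointly $C^k$, with $k\to\infty$ as $N\to\infty$.
Suppose $e_p$ itself has this regularity near $\Sigma_\tau\times\Sigma_\tau$. Solving the Cauchy problem first in $x$ and then in $y$ extends it to all times up to $\tau+d$. The assumption holds for $\tau=-1$, and finitely many steps cover $D$.
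\end{proof}

From now on $(g_0,\phi_0)$ is a classical solution satisfying \eqref{eq:newton}, and $(g_\hbar,\phi_\hbar,w_\hbar)$ is a smooth family that starts from it, with error $\cE(\hbar)$.
Let $h_\hbar$ be a smooth family of symmetric tensors supported in a compact subset of $\{t\ge0\}$. By lemma~\ref{lem:continuation}, the error of the continuation to the metrics $g_\hbar+\lambda h_\hbar$ is smooth in $(\hbar,\lambda)$. It thus has the form
\begin{equation}\label{eq:expansion}
  \cE(\hbar)+\lambda\,\cE'(\hbar,\lambda),\qquad \cE'(0,0)=\mathcal Dh_0,
\end{equation}
with $\cE'$ smooth. Here $\mathcal Dh$ is the linearization of $G+\Lambda g-T[\phi\otimes\phi]$ at $(g_0,\phi_0)$ in the direction $(h,\eta)$, where $\eta$ solves the linearized equation \eqref{eq:kg} and vanishes for $t<0$. The operator $\mathcal D$ is purely classical.

\begin{lemma}\label{lem:linear}
Let $K\Subset K'$ be boxes and let $S$ be $g_0$-conserved on $K'$. Then $\mathcal Dh=S$ on $K$ for some $h$ supported in a compact subset of $\{t\ge0\}$. This subset can be taken the same for all $K$ inside a given box.
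\end{lemma}

\begin{proof}
By lemma~\ref{lem:extension} we may assume that $S$ vanishes for $t\le0$ and is conserved for $t\le t_+$. It suffices to solve the linearized Einstein--Klein--Gordon system with source $(S,0)$ on $\{t\le t_+\}$, with $(h,\eta)=0$ for $t\le0$. Afterwards we multiply $h$ by a cut-off function equal to $1$ near the part of the causal past of the given box in $\{t\ge0\}$.

Conservation of $S$ means that the source annihilates the infinitesimal diffeomorphisms compactly supported in $\{t<t_+\}$. By \eqref{eq:newton} we can pass to the Einstein frame
\[
  \hat g=(1-\xi\phi^2)\,g,\qquad
  \dif\hat\phi=\frac{(1-\xi\phi^2+6\xi^2\phi^2)^{1/2}}{1-\xi\phi^2}\,\dif\phi ,
\]
in which the classical action is that of a minimally coupled field with a smooth potential. This change of variables is pointwise, invertible and covariant. It preserves the causal structure, and it transforms the source into one that again annihilates infinitesimal diffeomorphisms.

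In the Einstein frame put $\Gamma_b=\nabla^ah_{ab}-\frac12\nabla_b\tr h$, and subtract $\sg\Gamma-\frac12\hat g\dv\Gamma$ from the linearized Einstein equation. The resulting system is normally hyperbolic for $\eta$ and the trace reversal of $h$, and we solve it with zero data. The linearized Bianchi identity and the property of the source give $\Box\Gamma_b+\hat R_b{}^c\Gamma_c=0$ for $t\le t_+$. Hence $\Gamma=0$ there, and the original system holds.
\end{proof}

\begin{proposition}\label{prop:formal}
Let $K\Subset K_*$ be boxes, and suppose $\cE=O(\hbar^n)$ on $K_*$ with $1\le n<\infty$. Then there is $h_\hbar=O(\hbar^n)$ such that the error of the continuation to $g_\hbar+h_\hbar$ is $O(\hbar^\infty)$ on $K$.
\end{proposition}

\begin{proof}
Choose boxes $K_*\Supset K_n\Supset K_{n+1}\Supset\dots\Supset K$. Suppose that, after adding $\sum_{n\le i<j}\hbar^ih^{(i)}$ to the metric, the error is $\hbar^jS_j+O(\hbar^{j+1})$ near $K_j$. The error is conserved, so its leading coefficient $S_j$ is $g_0$-conserved on $K_j$. Lemma~\ref{lem:linear} gives $h^{(j)}$ with $\mathcal Dh^{(j)}=-S_j$ near $K_{j+1}$. By \eqref{eq:expansion} with $\lambda=\hbar^j$, adding $\hbar^jh^{(j)}$ makes the error $O(\hbar^{j+1})$ there.

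All $h^{(j)}$ are supported in one compact set, so there is a Borel sum $h_\hbar\sim\sum_j\hbar^jh^{(j)}$ supported in it. It differs from the partial sum over $i<j$ by $\hbar^j$ times a smooth family. By \eqref{eq:expansion} its error is $O(\hbar^j)$ on $K$, for every $j$.
\end{proof}

\section{Exact solutions}\label{sec:exact}

To remove the remaining error, we add a reservoir whose strength vanishes to all orders in $\hbar$ but is still much larger than that error.

\begin{theorem}\label{thm:main}
Let $(m,\xi)\ne(0,\frac16)$, and let $(M,g_0,\phi_0)$ be a smooth globally hyperbolic classical solution with non-compact Cauchy surfaces and $\xi\phi_0^2<1$. Let $(g_\hbar,\phi_\hbar,w_\hbar)$ be a smooth family starting from it, whose error is $O(\hbar^n)$ near a box $K$, where $1\le n\le\infty$.
Then there are $\hbar_0>0$ and a smooth family, defined for $0\le\hbar\le\hbar_0$, that differs from the given one by $O(\hbar^n)$ and solves the semiclassical Einstein equation \eqref{eq:sce} exactly on $K$.

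If a compact Lie group acts on $\Sigma$ and preserves $K$ and the given family, the new family can be chosen invariant.
\end{theorem}

\begin{proof}
Choose boxes $K\Subset K'\Subset K''\Subset K_*$ in the region where the error is $O(\hbar^n)$. By proposition~\ref{prop:formal} and lemma~\ref{lem:continuation} we may assume that $\cE(\hbar)=O(\hbar^\infty)$ on $K''$.
Let $\chi$ be a cut-off function supported in the interior of $K''$ and equal to $1$ near $K'$. Lemma~\ref{lem:flat} gives a smooth function $\lambda(\hbar)=O(\hbar^\infty)$, positive for $\hbar>0$, such that $\chi\cE/\lambda$ is smooth and $O(\hbar^\infty)$.

Let $A$ be the reservoir of proposition~\ref{prop:universal} for $K\Subset K'$. By lemma~\ref{lem:linear} there is $h$ with $\mathcal Dh=T[A]$ on $K'$. Let $(\tilde g_\hbar,\tilde\phi_\hbar,\tilde w_\hbar)$ be the continuation to the metrics
\[
  \tilde g_\hbar=g_\hbar+\lambda(\hbar)\,h .
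\]
By \eqref{eq:expansion}, its error near $K'$ is $\lambda(\hbar)S_\hbar$, where
\[
  S_\hbar=\frac{\chi\,\cE(\hbar)}{\lambda(\hbar)}+\cE'\big(\hbar,\lambda(\hbar)\big).
\]
The family $S_\hbar$ is smooth and $\tilde g_\hbar$-conserved on $K'$, and $S_0=\mathcal Dh=T[A]$ there. Since $A$ is a reservoir for $\tilde g_\hbar$, for small $\hbar$ there is a smooth family of positive bisolutions $W_\hbar$ with $T[W_\hbar]=S_\hbar$ on $K$. Consider
\[
  \Big(\tilde g_\hbar,\ \tilde\phi_\hbar,\ \tilde w_\hbar+\frac{\lambda(\hbar)}{\hbar}\,W_\hbar\Big).
\]
Since $\lambda/\hbar$ is smooth and non-negative, this is a smooth family whose last entry is a Hadamard two-point function. By \eqref{eq:affine} its error on $K$ is $\lambda S_\hbar-\lambda T[W_\hbar]=0$. All changes made after the use of proposition~\ref{prop:formal} are $O(\hbar^\infty)$.

In the presence of a compact group, take all boxes and $A$ invariant. The operator $\mathcal D$ commutes with the group, and the continuation of an invariant family to invariant metrics is invariant. We may therefore replace each $h^{(j)}$, then $h$, and finally $W_\hbar$ by its group average.
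\end{proof}

A constant family is smooth, and its error is $-\hbar\Tren[w_0]$. The case $n=1$ thus gives the existence of physical solutions in the sense of \cite{JKMS}.

\begin{theorem}\label{thm:limit}
Let $(m,\xi)$ and $(M,g_0,\phi_0)$ be as in theorem~\ref{thm:main}, let $w_0$ be any Hadamard two-point function on $(M,g_0)$, and let $K\subset M$ be compact. For every choice of the renormalization constants there are $\hbar_0>0$ and a smooth family $(g_\hbar,\phi_\hbar,w_\hbar)$, $0\le\hbar\le\hbar_0$, starting from $(g_0,\phi_0,w_0)$, that solves \eqref{eq:sce} exactly on $K$.
\end{theorem}

Restriction to a causally convex open subset of $K$ gives a globally hyperbolic spacetime with a Hadamard state on which \eqref{eq:sce} holds everywhere. As $K$ is arbitrary, for small $\hbar$ this subset can be made to contain any given compact set. Since $g_\hbar\to g_0$ in $C^\infty$, the exact solutions inherit the stable features of the classical one, such as the formation of a trapped surface.

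We finish with the application to black holes. Let $m=\Lambda=0$, $\xi\ne\frac16$ and $\phi_0=0$. Let $(M,g_0)$ be the Schwarzschild spacetime of mass parameter $\mathsf M_0>0$ in ingoing coordinates $(v,r)\in\RR\times(0,\infty)$. It is globally hyperbolic and has a rotationally invariant splitting with $\Sigma=\RR\times S^2$.
Dappiaggi, Moretti and Pinamonti \cite{DMP} constructed the Unruh state on this spacetime and proved that it is Hadamard and invariant under rotations and translations of $v$. Let $w_0$ be its two-point function and $\mathsf T=\Tren[w_0]$. By conservation,
\[
  L\doteq-4\pi r^2\,\mathsf T^r{}_v
\]
is constant. The number $\hbar L$ is the Hawking luminosity, which is positive by the mode computations of \cite{Hawking,Candelas}. The proof below does not use its sign.

\begin{corollary}\label{cor:bh}
For every compact $K\subset M$ there is a smooth family of spherically symmetric metrics and Hadamard states, starting from the Schwarzschild metric and the Unruh state, that solves \eqref{eq:sce} exactly on $K$ for small $\hbar$. Its Misner--Sharp mass on $K$ is
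\begin{equation}\label{eq:mass}
  \mathsf M_0-\frac{\hbar L}{8\pi}\,v-\frac{\hbar}{2}\int_{2\mathsf M_0}^r\mathsf T^v{}_v(r')\,r'^2\,\dif r'+O(\hbar^2).
\end{equation}
In particular, if $K$ contains a neighborhood of $\{r=2\mathsf M_0,\ |v|\le v_1\}$, there are marginally trapped spheres of area radius $2\mathsf M_0-\hbar Lv/(4\pi)+O(\hbar^2)$ for $|v|\le v_1$.
\end{corollary}

\begin{proof}
The first-order computation is that of Bardeen \cite{Bardeen}. The metric
\[
  -e^{2\nu}\big(1-2\mathsf M/r\big)\,\dif v^2+2e^{\nu}\,\dif v\,\dif r+r^2g_{S^2}
\]
has $G^v{}_v=-2\partial_r\mathsf M/r^2$, $G^r{}_v=2\partial_v\mathsf M/r^2$ and $G_{rr}=2\partial_r\nu/r$.
Let $\mathsf M$ be given by \eqref{eq:mass} without the remainder, and let $\nu=\frac\hbar2\int_{2\mathsf M_0}^r\mathsf T_{rr}\,r'\,\dif r'$. Enlarge $K$ to an invariant box, cut the perturbation off invariantly inside $\{t>0\}$, and continue the Unruh state by lemma~\ref{lem:continuation}.
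Near $K$ the coefficient of $\hbar$ in the error has only angular components. Being spherically symmetric and conserved, it vanishes. Theorem~\ref{thm:main} with $n=2$ and the group $SO(3)$ gives the family and \eqref{eq:mass}. The marginally trapped spheres are those whose area radius is twice the mass, and the implicit function theorem locates them.
\end{proof}

\section{Final comments}\label{sec:final}

We have shown that the runaway modes do not prevent the semiclassical Einstein equation from having solutions that stay close to general relativity for any prescribed finite time. The smooth exact families have precisely the Taylor series that perturbation theory predicts. In this sense backreaction computations of any order describe exact solutions.
The final correction to the state is a classical Gaussian noise, smaller than every power of $\hbar$. It plays the role that the choice of the initial acceleration plays in radiation reaction \cite{KS}.

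The theorems assert existence only. They do not give uniqueness or stability, and they do not allow the initial state to be prescribed beyond all orders in $\hbar$. The initial value formulation conjectured in \cite{JKMS} therefore does not follow from them. The states we obtain are in general mixed.

The number $\hbar_0$ depends on the region. Corollary~\ref{cor:bh} thus covers every fixed interval of advanced time, but not the times of order $\mathsf M_0^3/\hbar$ on which a finite fraction of the mass is radiated. To reach those one would need decay estimates in place of the Volterra iteration.

Non-compactness of $\Sigma$ is used in lemmas~\ref{lem:cones} and~\ref{lem:extension}. For a spatially closed universe the results apply to its non-compact covers and to the causal complement of any point. For the conformally invariant field the trace of the stress-energy tensor does not depend on the state, so the trace equation would have to be solved by other means.

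\appendix

\section{Operators, extensions and flat functions}

A family $A_p$ of continuous linear maps between Fr\'echet spaces is a \textbf{smooth family of operators} if $p\mapsto A_pf$ is smooth for every $f$. On spaces of test functions this is understood for each fixed compact support. By the Banach--Steinhaus theorem every $p$-derivative of such a family is equicontinuous, and compositions of smooth families are smooth.

Consider sections that are smooth on $\{t\le\tau+d\}$, vanish for $t\le\tau$ and are supported in a fixed compact set. Let $\|f\|_{k,T}$ be the $H^k$ norm over $\{t\le T\}$, formed with all spacetime derivatives.

\begin{definition}
An operator $A$ between such spaces has \textbf{order $r$}, respectively is a \textbf{Volterra operator of order $r$}, if
\[
  \|Af\|_{k,T}\le C_k\|f\|_{k+r,T},\qquad\text{respectively}\qquad
  \|Af\|_{k,T}^2\le C_k\int_\tau^T\|f\|_{k+r,T'}^2\,\dif T',
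\]
for all large $k$ and all $T\in[\tau,\tau+d]$, with constants independent of $T$ and $p$.
\end{definition}

Orders add under composition, and a composition with one Volterra factor is a Volterra operator. An operator of order $r-1$ is a Volterra operator of order $r$, because integration in $t$ gives $\|f\|_{k,T}^2\le C\int_\tau^T\|f\|_{k+1,T'}^2\,\dif T'$.
The standard energy estimates bound the derivatives of $\Delta_Rf$ up to order $k+1$, and those of $\cL^{-1}f$ up to order $k$, in $L^2(\Sigma_{T'})$ by $C_k\|f\|_{k,T'}$. Hence $\Delta_R$ and $\cL^{-1}$ are Volterra operators of orders $-1$ and $0$.

\begin{lemma}\label{lem:volterra}
If $\mathcal V_p$ is a smooth family of Volterra operators of order $0$ on one of these spaces, then $(1+\mathcal V_p)^{-1}$ exists and is a smooth family.
\end{lemma}

\begin{proof}
By induction $\|\mathcal V_p^nf\|_{k,T}^2\le(C_kd)^n\|f\|_{k,T}^2/n!$. The Neumann series thus converges in every $H^k$, and the inverses $N_p$ are equicontinuous. Smoothness follows by repeated use of $N_{p'}-N_p=-N_{p'}(\mathcal V_{p'}-\mathcal V_p)N_p$.
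\end{proof}

The next lemma uses the familiar fact that the divergence equation can be solved with control of supports, cf.\ \cite{Delay}. We give a direct proof that includes the parameters.

\begin{lemma}\label{lem:extension}
Let $K=[t_-,t_+]\times\Omega\Subset K'$ be boxes. There is a smooth family of operators $X$ on symmetric tensors such that $XS$ depends only on the restriction of $S$ to $K'$, is compactly supported in $\{t>0\}$ and equals $S$ on $K$. If $S$ is conserved on $K'$, then $XS$ is conserved for $t\le t_+$.
\end{lemma}

\begin{proof}
The set $\mathcal O=\{t>0\}\setminus K$ is connected, because $\Omega\ne\Sigma$. Call $x\in\mathcal O$ good if there is a smooth family of operators $Y\mapsto Z$ with the following properties: it is defined on the vector fields supported in some neighborhood of $x$, its values are symmetric tensors supported in a fixed compact subset of $\mathcal O$, and $\dv Z=Y$ for $t\le t_+$. The good set is open, and it contains all points with $t>t_+$.

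We show that it is closed in $\mathcal O$. Let $x$ be in its closure, and take a good point $y\ne x$ in a convex neighborhood of $x$ inside $\mathcal O$. Choose a point $o$ on the geodesic from $y$ through $x$, slightly beyond $x$. Let $(r,\vartheta^A)$ be the polar coordinates associated with $g_p$-normal coordinates at $o$, so that $\Gamma^a_{rr}=0$. For a symmetric tensor with $Z^{AB}=0$ and with $\varrho=|\det g|^{1/2}$, the equation $\dv Z=Y$ reads
\begin{align*}
  \varrho^{-1}\partial_r(\varrho Z^{rB})+2\Gamma^B_{rA}Z^{rA}&=Y^B,\\
  \varrho^{-1}\partial_r(\varrho Z^{rr})+\varrho^{-1}\partial_A(\varrho Z^{rA})+2\Gamma^r_{rA}Z^{rA}&=Y^r .
\end{align*}
For $Y$ supported near $x$ we solve these ordinary differential equations in turn, starting from zero. The solution is supported in a thin cone around the geodesic. We cut it off in $r$ near $y$. Then $\dv Z-Y$ is supported near $y$, where it can be removed. Hence $x$ is good, and so is every point of $\mathcal O$.

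Now let $\chi$ be supported in the interior of $K'$ and equal to $1$ near $K$. The vector field $Y^b=S^{ab}\nabla_a\chi$ has compact support in $\mathcal O$. A partition of unity gives $Z$ as above for this $Y$, and we put $XS=\chi S-Z$.
\end{proof}

The last lemma is a version of the classical division lemma for flat functions \cite{Tougeron}.

\begin{lemma}\label{lem:flat}
Let $E(\hbar,x)=O(\hbar^\infty)$ be smooth and supported in a fixed compact subset of $M$. There is a smooth function $\lambda(\hbar)=O(\hbar^\infty)$, positive for $\hbar>0$, such that $E/\lambda$ is smooth and $O(\hbar^\infty)$.
\end{lemma}

\begin{proof}
Let $\chi\ge0$ equal $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Choose $\varepsilon_1\le\frac12$ and $\varepsilon_{n+1}\le\frac12\varepsilon_n$ so small that $\hbar^{-n}\chi(\hbar/\varepsilon_n)E$ has $C^n$ norm at most $2^{-n}$. Put
\[
  \mu(\hbar)=1+\sum_{n\ge1}\hbar^{-n}\chi(\hbar/\varepsilon_n),\qquad\lambda=1/\mu .
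\]
Then $\mu E$ is smooth and $O(\hbar^\infty)$, and for every $n$ we have $\lambda\le\hbar^n$ near $0$.
For $\hbar<\varepsilon_1$ let $N\le1/\hbar$ be the number of indices with $\varepsilon_n>\hbar$. Then $\mu\ge\hbar^{1-N}$, and
\[
  |\mu^{(j)}|\le C_jN^{j+1}\hbar^{-N-j}\le C_j\hbar^{-2j-2}\mu .
\]
Hence $|\lambda^{(j)}|\le C_j'\hbar^{-4j}\lambda$, so $\lambda$ extends smoothly to $\hbar=0$ with all derivatives zero.
\end{proof}

\end{document}
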